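\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\parskip \medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}^{d,n}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\mg}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tmix}{T_{\mathrm{mix}}}
\newcommand{\trel}{T_{\mathrm{rel}}}
\newcommand{\tunif}{T_{\mathrm{unif}}}

\begin{document}

\title{Random walk on dynamical percolation:\\ mixing times at and near criticality}
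\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A walker moves at rate $1$ along the open edges of a percolation configuration on the torus of side $n$, while the edges refresh at rate $\mu$. In every dimension $d\ge2$ we prove that, for large $n$ and small $\mu$, the mixing time at $p_c$ is of smaller order than the subcritical value $n^2/\mu$, by a power of $\mu$, and of larger order than the supercritical value $n^2$. This confirms a prediction of Hermon and Sousi. For $d\ge11$ we find the relaxation time and the uniform mixing time up to constants for all $n$ and $\mu$, uniformly in the density across the phase transition. At $p_c$ they are
\[
\frac{n^2}{\mu^{3/4}}+\frac{\log(2+n\wedge\mu^{-1})}{\mu}
\qquad\text{and}\qquad
\frac{n^2}{\mu^{3/4}}+\frac{\log n\,\log(2+n\wedge\mu^{-1})}{\mu}.
\]

\noindent\emph{Keywords and phrases.} Dynamical percolation, critical percolation, random walk, mixing times, noise sensitivity.\\
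MSC 2020 \emph{subject classifications.} Primary 60K35, 60K37.
\end{abstract}

\section{Introduction}

Let each edge of the torus $\T=(\Z/n\Z)^d$, $n\ge3$, refresh at rate $\mu\in(0,1]$, becoming open with probability $p$ and closed otherwise. Call the configuration $\eta_t$. At rate $1$ a walker $X_t$ picks one of the $2d$ edges at its position and crosses it if it is open. The pair $(X_t,\eta_t)$ is reversible with respect to the product of the uniform measure and the percolation measure $\pi_p$. We write $\trel$, $\tmix$ and $\tunif$ for its relaxation time, its total variation mixing time and its uniform ($L^\infty$) mixing time.

Peres, Stauffer and Steif \cite{PSS} introduced this model and proved that $\tmix\asymp n^2/\mu$ for fixed $p<p_c=p_c(\Z^d)$. Hermon and Sousi \cite[Section 1.1]{HS} asked for the order of $\tmix$ at $p_c$. They predicted that in every dimension it lies strictly between the subcritical and the supercritical orders. Our first result proves this.

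\begin{theorem}\label{thm:crit}
Let $d\ge2$ and $p=p_c$. There are constants $C,n_0$ and a function $\Phi$ with $\Phi(\mu)\to\infty$ as $\mu\to0$ such that, for all $\mu$ and all $n\ge n_0\vee\mu^{-2}$,
\[
\Phi(\mu)\,n^2\le\tmix\le C\,n^2\mu^{-0.999}.
\]
\end{theorem}

In high dimensions we determine the dependence on all three parameters. Set
\[
\eps_*=|p-p_c|+\mu^{1/4},\qquad L=\eps_*^{-1/2},\qquad D=(p-p_c)_+^3+\frac{\mu}{\eps_*}.
\]

\begin{theorem}\label{thm:high}
Let $d\ge11$ and $p_0>0$. The following hold for all $n\ge3$, $\mu\in(0,1]$ and $p\in[p_0,1-p_0]$, with constants depending only on $d$ and $p_0$:
\begin{align*}
{\rm (i)}\quad&\trel\asymp\frac{n^2}{D}+\frac{\log(2+n\wedge L)}{\mu},\\
{\rm (ii)}\quad&\tunif\asymp\frac{n^2}{D}+\frac{\log n\,\log(2+n\wedge L)}{\mu},\\
{\rm (iii)}\quad&c\Big(\frac{n^2}{D}+\frac{\log n}{\mu}\Big)\le\tmix\le\tunif .
\end{align*}
In particular, at $p=p_c$ we have $\tmix\asymp n^2\mu^{-3/4}$ whenever $n\ge\mu^{-1/8}\log(2/\mu)$.
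\end{theorem}

Next, run the process on $\Z^d$ from $\delta_0\times\pi_p$. Let $X^1_t$ be the first coordinate of the walker and let $\sigma^2=\sigma^2(p,\mu)=\lim_{t\to\infty}\E[(X^1_t)^2]/t$ be the diffusion constant. On large tori it governs mixing, uniformly in $p$.

\begin{theorem}\label{thm:transfer}
Let $d\ge1$ and $p_0>0$. There is $n_0$ such that, for all $p\in[p_0,1-p_0]$, all $\mu$ and all $n\ge n_0\vee\mu^{-2}$,
\[
\trel\asymp\tmix\asymp\tunif\asymp n^2/\sigma^2(p,\mu),
\]
with constants depending only on $d$ and $p_0$.
\end{theorem}

Letting $n\to\infty$ in the last two theorems gives the following.

\begin{corollary}\label{cor:sigma}
For $d\ge11$ we have $\sigma^2(p,\mu)\asymp D$, uniformly in $\mu\in(0,1]$ and $p\in[p_0,1-p_0]$.
\end{corollary}

\begin{remarks}{\rm
1. The environment alone has relaxation time $1/\mu$, so one might expect $\trel\asymp n^2/\sigma^2+1/\mu$. Theorem \ref{thm:high}(i) shows that this fails near $p_c$. The reason is that the size of the walker's cluster passes from each dyadic scale to the next with the same stationary flux, of order $\mu$. These scales act as resistors in series.\\
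2. Theorem \ref{thm:high} gives $\tmix$ up to constants when $p$ stays away from $p_c$, and also whenever $n^2/D$ is the dominant term in (ii). For the remaining parameters it leaves a gap of at most a factor $\log(2+n\wedge L)$.\\
3. We have not optimized the exponent in Theorem \ref{thm:crit}, and our proof gives no rate for $\Phi$ when $d\le10$.}
\end{remarks}

\noindent{\bf Previous work.}\\
Hermon and Sousi \cite{HS} proved $\tmix\le Cn^2/\mu$ at every density, including $p_c$. For fixed $p$ with percolation probability above $1/2$, Peres, Sousi and Steif \cite{PSoS} bounded the mixing time by $n^2+1/\mu$ up to a power of $\log n$. Gu, Jiang, Peres, Shi, Wu and Yang \cite{GJ} showed that $\sigma^2\asymp1$ for fixed $p>p_c$. At $p_c$ they proved $\sigma^2\le C\mu^{c}$ for $d=2$ and $\sigma^2\le C\mu^{1/2}\log(1/\mu)$ for $d\ge11$; their lower bound there is the subcritical order $\mu$. The limit $\mu\to0$ of Corollary \ref{cor:sigma} concerns static percolation. The corresponding exponent was recently found in very high dimensions by Gu, Hutchcroft and Li \cite{GHL}, whose results we do not use.

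Several of our tools are borrowed. Lemma \ref{lem:SS} is the revealment argument of Schramm and Steif \cite{SS}, applied to the ghost field exploration of Hutchcroft \cite{Hut20}. Lemma \ref{lem:one} adapts the triangle argument of Aizenman and Newman \cite{AN}. Section \ref{sec:upper} uses dynamic renormalization as in \cite{BGN,GM}, and joins large clusters by sprinkling as in \cite{HN}. The half-space argument in Section \ref{sec:crit} is close to Zhang's work on critical flows \cite{Zh}. The logarithm in Theorem \ref{thm:high}(i) is a relative of the absence of exceptional times in high dimensions \cite{HPS}.

\noindent{\bf Organization.}\\
Section \ref{sec:back} contains background, and Section \ref{sec:transfer} proves Theorem \ref{thm:transfer}. Section \ref{sec:cap} gives two estimates on how easily the dynamics creates large clusters. Theorem \ref{thm:crit} is proved in Section \ref{sec:crit}. The lower and upper bounds of Theorem \ref{thm:high} are proved in Sections \ref{sec:lower} and \ref{sec:upper}. Section \ref{sec:open} lists open questions.

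\section{Background}\label{sec:back}

Constants $c,C$ may change from line to line and depend only on $d$ and $p_0$. We write $|x|$ for the sup norm, also on the torus, and $\langle x\rangle=1\vee|x|$.

\noindent{\bf Functions of the environment.}\\
Let $\hat g(S)$ be the coefficients of $g\in L^2(\pi_p)$ in the orthonormal basis $\prod_{e\in S}(\eta(e)-p)/\sqrt{p(1-p)}$. Let $\nabla_eg$ be the change in $g$ caused by opening $e$, and put
\[
\cI(g)=\sum_S|S|\,|\hat g(S)|^2=p(1-p)\sum_e\E|\nabla_eg|^2 .
\]
Then $\Var(g)\le\cI(g)$ and $\cI(|g|)\le\cI(g)$.

Suppose that $(\eta(e),\eta'(e))$ are i.i.d.\ pairs of Bernoulli variables with correlation $r$. Then $\E[g(\eta)\mid\eta']$ has coefficients $r^{|S|}\hat g(S)$. In particular, such conditional expectations do not increase $\cI$. For the monotone coupling of densities $a<b$ we have $r^2=\frac{a(1-b)}{b(1-a)}\le1-(b-a)$, and hence
\begin{equation}\label{eq:smooth}
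\cI\big(\E[g(\eta)\mid\eta']\big)\le\|g\|_2^2/(b-a).
\end{equation}

\noindent{\bf The spectrum.}\\
For a function $F(x,\eta)$ on the state space, let
\[
\cW(F)=n^{-d}\sum_{\{x,y\}}\E\big[\eta(xy)|F(x)-F(y)|^2\big],\qquad \cI(F)=n^{-d}\sum_x\cI(F(x,\cdot)),
\]
where the first sum is over edges. The Dirichlet form of the process is $\cE=\cW/(2d)+\mu\cI$.

Let $\theta_x\eta$ be the environment seen from $x$. For $k\in(2\pi/n)\Z^d\cap(-\pi,\pi]^d$, let $\mathcal H_k$ consist of the functions $F=e^{ik\cdot x}f(\theta_x\eta)$. These spaces are invariant under the generator and form an orthogonal decomposition of $L^2$. Let $\lambda(k)$ be the minimum of $\cE(F)/\|F\|_2^2$ over $\mathcal H_k$. The gap on $\mathcal H_0$ is $\mu$, attained by $\sum_e(\eta(e)-p)$. Thus
\begin{equation}\label{eq:gap}
\trel^{-1}=\mu\wedge\min_{k\ne0}\lambda(k).
\end{equation}
For any edge $\{x,y\}$, the triangle inequality gives
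\begin{equation}\label{eq:edge}
p\,|\E F(x)-\E F(y)|^2\le3\E\big[\eta(xy)|F(x)-F(y)|^2\big]+3\Var F(x)+3\Var F(y).
\end{equation}
Together with $\|f\|_2^2\le|\E f|^2+\cI(f)$, this yields the bound (compare \cite{HS})
\begin{equation}\label{eq:crude}
\lambda(k)\ge c\mu|k|^2 .
\end{equation}

\noindent{\bf Mixing times.}\\
We define $\tmix$ and $\tunif$ with threshold $1/4$ and the worst initial state. Recall that $\trel\log2\le\tmix\le\tunif$, and that $\tunif$ is twice the time at which the worst squared $L^2$ distance reaches $1/4$; see \cite{LPW}.

\begin{lemma}\label{lem:mix}
If $b\le\mu$ and $\lambda(k)\ge a|k|^2\wedge b$ for all $k\ne0$, then $\tunif\le C(n^2/a+b^{-1}\log n)$.
\end{lemma}

\begin{proof}
Fix an initial state. Let $g^t$ be the density at time $t$ with respect to equilibrium, and let $g^t_k$ be its projection on $\mathcal H_k$. Take $t_0=C\mu^{-1}\log n$ with $C$ large. The law of $\eta_{t_0}$ has density at most $2$ with respect to $\pi_p$, so $g^{t_0}\le2n^d$. Therefore $\|g_0^{2t_0}-1\|_2\le2n^de^{-\mu t_0}\le1/4$.

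The function $g_k^t$ is an average of translates of $g^t\ge0$ multiplied by phases, so $|g^t_k|\le g^t_0$ pointwise. Hence
\[
\|g^{2t_0+t}-1\|_2^2\le\tfrac1{16}+2\sum_{k\ne0}e^{-2t\lambda(k)},
\]
which is at most $1/4$ for $t=C(n^2/a+b^{-1}\log n)$.
\end{proof}

\noindent{\bf Percolation.}\\
We write $\cC(x)$ for the cluster of $x$, $\rad(x)=\max_{y\in\cC(x)}|y-x|$, and $\rad_{\rm int}(x)$ for the same radius in the graph metric of the cluster. We drop $x$ when it is the origin. Let $\tau_p(x,y)=\tau_p(y-x)=\bP_p(x\leftrightarrow y)$ and $\chi(p)=\sum_x\tau_p(x)$. We use the Harris and BK inequalities and the tree-graph bound freely (see \cite{Gr}); the last gives $\E|\cC|^2\le\chi^3$. Cluster sizes on $\T$ are stochastically dominated by those on $\Z^d$ \cite[Theorem 1]{BS}.

For $d\ge11$ the following are known, for $s,r\ge1$ and $0<\eps<p_c$:
\begin{align}
&\tau_{p_c}(x)\asymp\langle x\rangle^{2-d}&&\text{\cite{Hara,FH}},\label{eq:tau}\\
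&\chi(p_c-\eps)\le C_0/\eps&&\text{\cite{AN}},\label{eq:chi}\\
&\bP_{p_c}(|\cC|\ge s)\le Cs^{-1/2}&&\text{\cite{BA}},\label{eq:vol}\\
&\bP_{p_c}(\rad_{\rm int}\ge s)\le C/s&&\text{\cite{KN09}},\label{eq:int}\\
&\bP_{p_c-\eps}(\rad\ge r)\le Cr^{-2}e^{-c\sqrt\eps\,r}&&\text{\cite{KN11,HMS,CHS}}.\label{eq:arm}
\end{align}
By \eqref{eq:tau}, the convolution powers satisfy $\tau_{p_c}^{*j}(x)\le C\langle x\rangle^{2j-d}$ for $j\le4$.

\section{The diffusion constant and the mixing time}\label{sec:transfer}

On $\Z^d$, associate with a function $f$ of the environment the function $F=x_1+f(\theta_x\eta)$. Its energies per site are $\cW(F)=\sum_{i=1}^d\E[\eta(0e_i)(F(e_i)-F(0))^2]$, $\cI(F)=\cI(f)$ and $\cE=\cW/(2d)+\mu\cI$.

Let $-H$ be the generator of the environment seen from the walker, and let $\varphi$ be the local drift in direction $e_1$. The formula of \cite{DFGW} for reversible environments reads
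\[
\E[(X^1_t)^2]=\frac{pt}{d}-2\int_0^t(t-s)\langle\varphi,e^{-sH}\varphi\rangle\,ds .
\]
Expanding the square gives $2\cE(F)=p/d-4\langle\varphi,f\rangle+2\langle f,Hf\rangle$. Hence, if $T$ is an independent exponential time of rate $\mu$,
\begin{equation}\label{eq:var}
\sigma^2=2\inf_f\cE(F),\qquad \mu\,\E[(X^1_T)^2]=2\inf_f\big\{\cE(F)+\mu\|f\|_2^2\big\}.
\end{equation}
The infima may be taken over local functions of mean zero. For these, $\mu\|f\|_2^2\le\cE(F)$. So $v=\E[(X_T^1)^2]$ satisfies
\begin{equation}\label{eq:v}
\sigma^2\le\mu v\le2\sigma^2 .
\end{equation}
Also $c\mu\le\sigma^2\le1$, by \eqref{eq:edge} and by taking $f=0$.

\begin{proof}[{\bf Proof of Theorem \ref{thm:transfer}}]
Start the process on $\T$ from $\delta_0\times\pi_p$ and let $\phi(k)=\E\cos(k\cdot X_T)$. This is the integral of $\mu/(\mu+\lambda)$ against the spectral measure of the function $e^{ik\cdot x}\in\mathcal H_k$. A normalized minimizer $e^{ik\cdot x}f(\theta_x\eta)$ for $\lambda(k)$ has $|\E f|^2\ge1-\lambda(k)/\mu$. It follows that
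\begin{equation}\label{eq:phi}
1-\frac{2\lambda(k)}{\mu}\le\phi(k)\le\frac{\mu}{\mu+\lambda(k)} .
\end{equation}

The number $N$ of attempted jumps before $T$ satisfies $\bP(N\ge j)=(1+\mu)^{-j}$. Since $v\ge c$, we can choose $j_0=C\mu^{-1}\log(2/\mu)$ so that $\E[N^2;N>j_0]\le v/2$. If $n\ge n_0\vee\mu^{-2}$ and $n_0$ is large, then $j_0<n/10$. The walks on $\T$ and on $\Z^d$ can therefore be coupled to agree on $\{N\le j_0\}$.

For $|k|\le1/j_0$ we have $|k\cdot X_T|\le1$ on that event. By the lattice symmetries, $1-\phi(k)\asymp v|k|^2$ for such $k$. Taking $k=2\pi e_1/n$ in \eqref{eq:phi} and using \eqref{eq:v} gives $\trel\ge cn^2/\sigma^2$.

In the other direction, \eqref{eq:phi} gives $\lambda(k)\ge c\sigma^2|k|^2$ for $|k|\le1/j_0$, and \eqref{eq:crude} gives $\lambda(k)\ge c\mu/j_0^2$ for the other $k$. By Lemma \ref{lem:mix},
\[
\tunif\le C\big(n^2/\sigma^2+\mu^{-1}j_0^2\log n\big).
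\]
The second term is at most $Cn^{3/2}\log^3n\le Cn^2/\sigma^2$.
\end{proof}

\section{Capacity of large clusters}\label{sec:cap}

Let $\omega$ be percolation with density $q$. Declare each vertex a \emph{ghost} independently with probability $h$, and let $W$ be the set of vertices whose cluster contains a ghost. Put $\mg=\bP(0\in W)$, computed on $\Z^d$.

\begin{lemma}\label{lem:SS}
Consider percolation on any subgraph of $\Z^d$. Let $Z$ be a finite linear combination of the indicators $\one\{y\in W\}$, and let $\nu=\E[Z\mid\omega]$. For $0<t\le1$,
\[
\sum_{S\ne\emptyset}(1-t)^{|S|}\hat\nu(S)^2\le2\mg\,t^{-2}\,\Var Z .
\]
\end{lemma}

\begin{proof}
By approximation, assume that the graph is finite. Reveal the ghosts and explore their clusters. Let $\mathcal A$ be the information obtained and $J$ the set of edges examined. Then $Z$ is $\mathcal A$-measurable and $\bP(e\in J)\le2\mg$.

Fix $j\ge1$ and let $g$ be the part of $\nu$ of degree exactly $j$. Given $\mathcal A$, regard $g$ as a function of the unexamined edges. Its coefficient at a set $S$ of size $j$ disjoint from $J$ is still $\hat g(S)$. By Parseval's identity,
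\[
\E[g^2\mid\mathcal A]\ge\E[g\mid\mathcal A]^2+\sum_{S\cap J=\emptyset}\hat g(S)^2 .
\]
Taking expectations gives $\|\E[g\mid\mathcal A]\|_2^2\le2j\mg\|g\|_2^2$. Since $\|g\|_2^2=\E\big[\E[g\mid\mathcal A](Z-\E Z)\big]$, we obtain $\|g\|_2^2\le2j\mg\Var Z$. Now use $\sum_jj(1-t)^j\le t^{-2}$.
\end{proof}

\begin{proposition}\label{prop:cap}
Let $s\ge2$, $h=1/s$ and $g\in L^2(\pi_q)$ on $\Z^d$. Write $\|g\|_*^2=\cI(g)+\|g\|_2^2$.\\
(i). For all $d$ and $q$, we have $\E[|g|;|\cC|\ge s]\le C\mg^{3/4}\|g\|_*$.\\
(ii). Let $d\ge11$, $q=p_c-\eps$ with $\eps$ small, and $s=\alpha\eps^{-2}$ with $\alpha>0$ fixed. Then
\[
\E[|g|;|\cC|\ge s]\le C(\alpha)\,\eps\sqrt{\log(1/\eps)}\;\|g\|_* .
\]
\end{proposition}

\begin{proof}
Let $\nu=\bP(0\in W\mid\omega)\ge\frac12\one\{|\cC|\ge s\}$ and $Q(t)=\sum_S(1-t)^{|S|}\hat\nu(S)^2$. Then $Q$ is decreasing and $Q(0)\le\mg$. By Cauchy--Schwarz,
\begin{equation}\label{eq:dual}
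\E[|g|\nu]^2\le\|g\|_*^2\sum_S\frac{\hat\nu(S)^2}{1+|S|}=\|g\|_*^2\int_0^1Q(t)\,dt .
\end{equation}

(i). Lemma \ref{lem:SS} gives $Q(t)\le\mg\wedge3\mg^2t^{-2}$, so the integral is at most $C\mg^{3/2}$.

(ii). Here $\mg\le h\chi(q)\le C\eps$. By \eqref{eq:dual} it is enough to show that $Q(t)\le C\eps^2/t$ for $\eps\le t\le1/2$.

Let $\omega^-\le\omega$ be the thinning whose squared correlation with $\omega$ is $1-t$. Its density $q^-$ satisfies $q-q^-\asymp t$. We have $Q(t)=\E u^2$, where $u=\bP(0\in W\mid\omega^-)$.

Let $\cC$ now be the $\omega^-$-cluster of $0$. Let $Z$ count the edges $\{x,y\}$ with $x\in\cC$ and $y\notin\cC$ for which $y$ is $\omega$-connected to a ghost in $\Z^d\setminus\cC$. If $0\in W$, then either $\cC$ contains a ghost or one of these edges is $\omega$-open. Thus
\[
u\le h|\cC|+Ct\,\E[Z\mid\omega^-].
\]
Given $\cC$, the configurations on $\Z^d\setminus\cC$ keep their original joint law. So $\E[Z\mid\cC]\le2d\mg|\cC|$, and Lemma \ref{lem:SS} on this subgraph gives
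\[
\Var\big(\E[Z\mid\omega^-]\,\big|\,\cC\big)\le2\mg\,t^{-2}\,\Var(Z\mid\cC).
\]
In any subgraph, the BK inequality bounds the covariance of $\one\{y\in W\}$ and $\one\{y'\in W\}$ by $\bP(y\leftrightarrow y',\,y\in W)\le\mg\,\tau_q^{*2}(y-y')$. By the tree-graph bound,
\[
\E\Var(Z\mid\cC)\le C\mg\,\E\sum_{x,x'\in\cC}\tau_{p_c}^{*2}(x-x')\le C\mg\,\chi(q^-)\,\tau_{p_c}^{*4}(0)\le C\mg/t .
\]
Finally $\E|\cC|^2\le Ct^{-3}$. Altogether $\E u^2\le C(h^2t^{-3}+\mg^2/t)\le C\eps^2/t$.
\end{proof}

\section{Proof of the critical bounds in all dimensions}\label{sec:crit}

In this section we prove Theorem \ref{thm:crit}. For $d\ge11$ it is contained in Theorem \ref{thm:high}, so let $2\le d\le10$ and $p=p_c$. By Theorem \ref{thm:transfer}, it suffices to prove the following two propositions.

\begin{proposition}
We have $\sigma^2(p_c,\mu)\to0$ as $\mu\to0$.
\end{proposition}

\begin{proof}
Fix $r$. Give length $1$ to the edge $\{z-e_1,z\}$ if $z$ is connected to distance $r$ within the half-space $\{x:x_1\ge z_1\}$. Let $\pi(r)$ be the probability of this event, and give all other edges length $0$. There is no percolation in a half-space at $p_c$ (\cite{BGN}, \cite[Theorem 7.35]{Gr}), so $\pi(r)\to0$.

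Consider an open path from $y$ to $x$. For each $j$ with $y_1<j\le x_1-r$, the edge by which the path last enters the half-space of first coordinate at least $j$ has length $1$. The induced distance $\varrho$ on clusters therefore satisfies $\varrho(y,x)\ge x_1-y_1-r$.

Let $F(x)=\inf_{y\in\cC(x)}\{y_1+\varrho(y,x)\}$. Then $F=x_1+f(\theta_x\eta)$ with $|f|\le r$, and $\cW(F)\le\pi(r)$. Since $\cW$ is continuous in $f\in L^2$, some local function has $\cW\le2\pi(r)$. By \eqref{eq:var}, $\limsup_{\mu\to0}\sigma^2\le2\pi(r)$.
\end{proof}

\begin{proposition}
We have $\sigma^2(p_c,\mu)\ge c\mu^{0.999}$.
\end{proposition}

\begin{proof}
Since $\sigma^2\ge c\mu$, we may take $\mu$ small.

Step 1: a volume scale.\\
Let $a(s)=\E[|\cC|\wedge s]$. The Aizenman--Barsky magnetization bound \cite{AB} gives $c\sqrt s\le a(s)\le s$. Let $s'$ be a power of $2$ of order $\mu^{-1/42}$. Some power of two $s\in[s',s'^3]$ satisfies $a(2s)\ge1.1\,a(s)$, because otherwise $a(s'^3)\le s'^{1.3}$.

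Fix this $s$ and take $h=1/s$, so that $\mg\asymp a(s)/s$. As $a(2s)-a(s)\le s\,\bP(|\cC|\ge s)$, we have
\[
\varpi:=\bP(|\cC|\ge s)\ge c\mg\ge cs^{-1/2}.
\]

Step 2: a length scale.\\
Let $u=\lceil s/\log^2s\rceil$ and $\Lambda=[-r,r]^d$. Let $\mathcal K$ be the largest number of points that a cluster has in $\Lambda$. By Markov's inequality, $\bP(\mathcal K\ge u)\le|\Lambda|a(s)/u^2$. This is at most $1/e$ for a suitable integer
\[
r\asymp\big(s/(\mg\log^4s)\big)^{1/d}.
\]
Hutchcroft's universal tightness theorem \cite[Theorem 2.2]{Hut21} says that then $\bP(\mathcal K\ge\lambda u)\le Ce^{-c\lambda}$ for all $\lambda\ge1$. In particular,
\begin{equation}\label{eq:tight}
\bP(|\cC\cap\Lambda|>s/4)\le\varpi/4 .
\end{equation}

Step 3: the energy of a test function.\\
Let $f$ be local with mean zero, and let $\cW,\cI$ be the energies of $x_1+f(\theta_x\eta)$. Exchanging the first and the $i$th coordinates turns $f$ into a function $f_i$. Put $\mathbf f=(f_1,\dots,f_d)$ and $\mathbf F(x)=x+\mathbf f(\theta_x\eta)$.

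Call $x$ \emph{calm} if $\mathbf F$ changes by at most $1/s$ along every open edge within distance $s$ of $x$. The origin fails to be calm with probability at most $Cs^{d+2}\cW$. Let $\mathcal S$ be the set of calm $x$ with
\[
|\cC(x)|\ge s,\qquad|\cC(x)\cap(x+\Lambda)|\le s/4,\qquad|\mathbf f(\theta_x\eta)|\le r/4 .
\]
Let each $x\in\mathcal S$ spread a unit mass uniformly over its intrinsic ball of radius $s$, which has at least $s$ points. If $x$ and $x'$ both send mass to $y$, then $|\mathbf F(x)-\mathbf F(x')|\le2$, so $|x-x'|\le r$. Hence $y$ receives mass from at most $s/4$ points, and it receives none unless $|\cC(y)|\ge s$. By translation invariance the expected masses sent and received are equal, so $\bP(0\in\mathcal S)\le\varpi/4$.

Together with \eqref{eq:tight}, this leaves two possibilities. The first is that the origin fails to be calm with probability at least $\varpi/4$. Then $\cW\ge cs^{-13}$.

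The second is that $\bP(|\cC|\ge s,\,|\mathbf f|>r/4)\ge\varpi/4$. Then Proposition \ref{prop:cap}(i) gives $r\mg\le C\mg^{3/4}\cI^{1/2}$. Therefore
\[
\cI\ge cr^2\mg^{1/2}\ge c\,s^{2/d}\,\mg^{1/2-2/d}\log^{-4}s\ge cs^{1/21}.
\]
For the last step use $\mg\le1$ if $d\le4$. If $4<d\le10$, use $\mg\ge cs^{-1/2}$ and $3/d-1/4\ge1/20$.

By \eqref{eq:var}, $\sigma^2\ge c\min(s^{-13},\mu s^{1/21})\ge c\min(\mu^{39/42},\mu^{1-1/882})$.
\end{proof}

\section{Proofs of the mixing time lower bounds in high dimensions}\label{sec:lower}

From now on $d\ge11$. We begin with the test functions responsible for the logarithm.

\begin{lemma}\label{lem:log}
If $r=n\wedge L$ is large enough, then $\lambda(k)\le C\mu/\log r$ for all $|k|\le r^{-1/2}$.
\end{lemma}

\begin{proof}
Let $s_0=r^{1/4}$. A tree with at most $s_0$ edges survives the thinning from density $p_c+\eps_*$ to $p_c$ with probability at least $c$. So \eqref{eq:vol} gives $\bP_p(|\cC|\ge u)\le Cu^{-1/2}$ for $u\le s_0$. Define $F\in\mathcal H_k$ by
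\[
F(x,\eta)=\Big(1-\frac{\log|\cC(x)|}{\log s_0}\Big)_+\frac1{|\cC(x)|}\sum_{y\in\cC(x)}e^{ik\cdot y}.
\]
Then $\cW(F)=0$ and $\|F\|_2^2\ge\bP(|\cC|=1)\ge c$.

Opening an edge changes $F(0)$ only if $|\cC|<s_0$ and the edge joins $\cC$ to another cluster $\cC'$. The change is then at most
\[
\frac1{\log s_0}\log\Big(1+\frac{|\cC'|\wedge s_0}{|\cC|}\Big)+Cs_0|k| .
\]
Given $\cC$, the size of $\cC'$ is dominated by that of an independent cluster. The square of the logarithm thus has conditional mean at most $C|\cC|^{-1/2}$. There are at most $2d|\cC|$ edges to consider, so
\[
\cI(F)\le\frac{C}{\log^2s_0}\,\E\big[|\cC|^{1/2};|\cC|<s_0\big]+Cs_0^3|k|^2\le\frac C{\log r}.\qedhere
\]
\end{proof}

Next we construct test functions for the term $n^2/D$. Let $\psi(x)=|x|$ on $\T$. This function is $1$-Lipschitz and has variance of order $n^2$.

\begin{lemma}\label{lem:sub}
Let $p=p_c-\eps$ and $n\ge\eps^{-1/2}$. Let $G(x,\eta)$ be the average of $\psi$ over $\cC(x)$. Then $\cW(G)=0$ and $\cI(G)+\|G-\psi\|_2^2\le C/\eps$.
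\end{lemma}

\begin{proof}
Suppose that the closed edge $e=\{u,v\}$ joins distinct clusters $\cC\ni u$ and $\cC'\ni v$. Then
\[
\sum_x|\nabla_eG(x)|^2=\frac{|\cC||\cC'|}{|\cC|+|\cC'|}\,(G(u)-G(v))^2\le3\,(|\cC|\wedge|\cC'|)\big(\rad(u)^2+\rad(v)^2+1\big).
\]
By \eqref{eq:vol}, the conditional mean of $|\cC|\wedge|\cC'|$ given $\cC$ is at most $C|\cC|^{1/2}$, and the same holds with the two clusters exchanged. So both $\cI(G)$ and $\|G-\psi\|_2^2$ are at most $C\,\E[|\cC|^{1/2}(1+\rad^2)]$.

We have $\E[|\cC|;\rad<2r]\le Cr^2$. This follows from \eqref{eq:tau} if $4r<n$, and from \eqref{eq:chi} otherwise. By Cauchy--Schwarz and \eqref{eq:arm},
\[
\E\big[|\cC|^{1/2};\,r\le\rad<2r\big]\le Ce^{-c\sqrt\eps\,r}.
\]
Multiplying by $r^2$ and summing over dyadic $r$ gives $C/\eps$.
\end{proof}

\begin{lemma}\label{lem:near}
Let $\eps$ be small, $\ell=\lceil\eps^{-1/2}\rceil$, $n\ge10\ell$ and $p\le p_c+\eps$. There is a function $F$ with $|F-\psi|\le7\ell$, $\cW(F)\le C\eps^3$ and $\cI(F)\le C/\eps$.
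\end{lemma}

\begin{proof}
We first work with a configuration $\eta^+$ of density $p_c+2\eps$. Let $s\le2\ell^2$. A path of length at most $s$ survives the thinning to density $p_c(1-1/(2s))$, or to density $p_c$, with probability at least $c$. A surviving geodesic is still a geodesic. Hence \eqref{eq:arm} and \eqref{eq:int} give, on $\Z^d$,
\begin{gather}
\bP(\text{an open path of length at most $s$ joins $0$ to distance $r$})\le Cr^{-2}e^{-cr/\sqrt s},\label{eq:short}\\
\bP(\rad_{\rm int}\ge s)\le C/s,\qquad\bP(\rad\ge r)\le Cr^{-2}\quad(r\le\ell).\label{eq:arms}
\end{gather}
The last bound follows from the first two with $s=r^2$. On $\T$ we apply these bounds only inside boxes of radius $\ell+1$.

Step 1: a function with small $\cW$.\\
Let $t(u)$ be the least $t$ for which there are two edge-disjoint open paths from $u$ to distance $\ell$, one of them of length at most $t$. Put $w(u)=\ell/(t(u)\wedge\ell^2)$, and $w(u)=0$ if there are no two such paths. By BK, \eqref{eq:short} and \eqref{eq:arms},
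\[
\E w(u)^2\le C\ell^{-6}+C\sum_{t\le2\ell^2\text{ dyadic}}\frac{\ell^2}{t^2}\,\ell^{-4}e^{-c\ell/\sqrt t}\le C\eps^3 .
\]

Consider an open self-avoiding path from $x$ to $y$. For each $j\ge1$ with $(3j+4)\ell\le|x-y|$, look at its piece between the first visits to distances $3j\ell$ and $3(j+1)\ell$ from $x$. Let $t_j$ be the length of this piece. From any vertex $u$ of the piece, the path reaches distance $\ell$ from $u$ in both directions, and in one direction it does so within the piece. So $w(u)\ge\ell/t_j$, and the piece contributes at least $\ell$ to the sum of $w$ along the path. The total is at least $(|x-y|-7\ell)/3$.

Give each open edge $\{u,v\}$ the length $3w(u)+3w(v)$. The induced distance then satisfies $\varrho(x,y)\ge|x-y|-7\ell$. On clusters of diameter greater than $\ell$, set
\[
F^+(x)=\min_{y\in\cC(x)}\{\psi(y)+\varrho(x,y)\}.
\]
On the other clusters let $F^+$ be the cluster average of $\psi$. Then $|F^+-\psi|\le7\ell$ and $\cW(F^+)\le C\eps^3$.

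Step 2: comparison with a subcritical average.\\
Let $\omega\le\eta^+$ be the thinning to density $p_c-\eps$, and let $G$ be as in Lemma \ref{lem:sub}. We claim that, for every $x$,
\begin{equation}\label{eq:compare}
\E|F^+(x,\eta^+)-G(x,\omega)|^2\le C .
\end{equation}
Let $\cC$ and $\cC'\subseteq\cC$ be the clusters of $x$ in $\eta^+$ and $\omega$.

The event that $\cC$ has diameter greater than $\ell$ has probability at most $C\eps$. On it, the difference is at most $7\ell$ plus the radius of $\cC'$. By \eqref{eq:arm} this event contributes at most $C$.

On the complement, write $\rad$ and $\rad_{\rm int}$ for the radii of $\cC$ about $x$. The squared difference is at most $4\,\rad^2\,|\cC\setminus\cC'|/|\cC|$. Given $\eta^+$, each point of $\cC$ lies outside $\cC'$ with probability at most $C\eps(\rad_{\rm int}\wedge\ell^2)$. This event therefore contributes at most
\[
C\eps\,\E\big[\rad^4+(\rad_{\rm int}\wedge\ell^2)^2;\ \rad\le\ell\big]\le C\eps\ell^2\le C,
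\]
by \eqref{eq:arms}. This proves \eqref{eq:compare}.

Step 3: smoothing.\\
Let $\eta\le\eta^+$ be the thinning to density $p$, and set $F=\E[F^+\mid\eta]$. Jensen's inequality gives $\cW(F)\le\cW(F^+)$. With $G^+=\E[G(\cdot,\omega)\mid\eta^+]$, we get from Lemma \ref{lem:sub}, \eqref{eq:smooth} and \eqref{eq:compare} that
\[
\cI(F)\le2\cI(\E[G^+\mid\eta])+2\cI(\E[F^+-G^+\mid\eta])\le2\cI(G)+C/\eps\le C/\eps .\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of the lower bounds in Theorem \ref{thm:high}}]
We first show that $\trel\ge cn^2/D$. Let $C_1$ be a large constant. If $n\le C_1L$, then $n^2/D\le C_1^2/\mu\le C_1^2\trel$.

If $n>C_1L$, it suffices to find a function with $\cE\le CD$ at $L^2$ distance at most $CL$ from $\psi$, since such a function has variance of order $n^2$. If $p\le p_c-\mu^{1/4}$, use Lemma \ref{lem:sub}. Otherwise $\eps_*^3\le CD$. In that case use Lemma \ref{lem:near} with $\eps=\eps_*$ if $\eps_*$ is small, and $\psi$ itself if it is not.

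Lemma \ref{lem:log} with $k=2\pi e_1/n$, together with \eqref{eq:gap}, completes the lower bound in (i).

For (iii), start with all edges closed. For large $n$, the number of open edges at time $\mu^{-1}\log n$ is still many standard deviations from its equilibrium mean. Thus $\tmix\ge c\mu^{-1}\log n$; for bounded $n$ this follows from $\trel\ge1/\mu$.

For (ii), it remains to treat large $r=n\wedge L$. At time $t=\tunif$ the trace of the semigroup is at most $5/4$, so $\sum_ke^{-t\lambda(k)}\le5/4$. Lemma \ref{lem:log} applies to at least $cn^{d/2}$ values of $k$. Hence $t\ge c\mu^{-1}\log n\log r$.
\end{proof}

\section{Proof of the mixing time upper bounds in high dimensions}\label{sec:upper}

\subsection{Sketch of proof}

We must show that a function $F\in\mathcal H_k$ close to $e^{ik\cdot x}$ has large energy. At density $p_c-\eps$, a large cluster has about $\eps^{-2}$ vertices, intrinsic diameter about $\eps^{-1}$, and diameter about $\ell\asymp\eps^{-1/2}$. We show that sprinkling extra edges with density $K\eps$ joins such clusters into many disjoint chains that advance in the direction $e_1$.

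By Proposition \ref{prop:cap}(ii), $F$ is close to $e^{ik\cdot x}$ on the two ends of a typical chain, unless $\cI(F)\ge c/\log(1/\eps)$. So $F$ has to vary along the chains.

The sprinkled graph may be denser than $\pi_p$. We therefore split the sprinkled edges into a bounded number of colors, each of which is available at density $p$. Variation of $F$ within a color is paid for by $\cW$, and a change of color is paid for by $\cI$.

\subsection{Some percolation preliminaries}

Let $\eps$ be small and $q=p_c-\eps$. Let $\omega$ be $q$-percolation on $\Z^d$, and write $\tau=\tau_q$ and $\chi=\chi(q)$. The notation $o(\cdot)$ refers to $\eps\to0$.

Suppose that $0\leftrightarrow x$ at density $p_c$ but not at density $q$, in the monotone coupling. Then some edge of an open path is lost in the thinning. By BK, $\tau_{p_c}(x)-\tau(x)\le C\eps\langle x\rangle^{4-d}$. We can therefore fix $a>0$ so that, with $\ell=\lfloor a\eps^{-1/2}\rfloor$,
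\begin{equation}\label{eq:taulow}
\tau(x)\asymp\langle x\rangle^{2-d}\qquad\text{for }|x|\le12\ell .
\end{equation}

We use the oriented lattice of \emph{sites} $v=(i,j)\in\Z^2$ with $i+j$ even and \emph{arrows} $(i,j)\to(i+1,j\pm1)$. We call $i$ the level of $v$. For a large constant $N$, set
\[
z_v=(8i\ell,4j\ell,0,\dots,0),\qquad Z_v=z_v+[-\ell,\ell]^d,\qquad\Lambda_v=z_v+[-N\ell,N\ell]^d .
\]
Let $Z_v^+=z_v+[-2\ell,2\ell]^d$. If $u\to v$, then points of $Z_u^+$ and $Z_v$ are at distance between $5\ell$ and $11\ell$. For a set of vertices $U$, define
\[
h_U(y,v)=\eps\sum_{z\in Z_v}\bP(y\leftrightarrow z\text{ in }\Lambda_v\setminus U).
\]
This is at most $C_0$, by \eqref{eq:chi}, and it is decreasing in $U$. By BK,
\begin{equation}\label{eq:damage}
h_{U\cup U'}(y,v)\ge h_U(y,v)-C_0\sum_{x\in U'\cap\Lambda_v}\tau(y,x).
\end{equation}

Let $u\to v$ and $y\in Z_u^+$. By \eqref{eq:taulow}, $\sum_{z\in Z_v}\tau(y,z)\ge c/\eps$. By Cauchy--Schwarz and \eqref{eq:arm},
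\[
\E[|\cC(y)|;\,\cC(y)\not\subseteq\Lambda_v]\le C\chi^{3/2}/(N\ell)\le C/(N\eps).
\]
We can thus fix $N\ge20$ and $\kappa_0>0$ such that
\begin{equation}\label{eq:hzero}
h_\emptyset(y,v)\ge\kappa_0\qquad\text{whenever }u\to v\text{ and }y\in Z_u^+ .
\end{equation}

Call $U$ \emph{sparse} if $|U\cap\Lambda_v|\le\delta\ell^{d-2}$ for every $v$. The next lemma is the inductive step of the construction.

\begin{lemma}\label{lem:one}
There are constants $\kappa\in(0,\kappa_0/2)$ and $\delta,A,\alpha,c>0$ with the following property for all small $\eps$. Let $u\to v\to w$, let $U$ be sparse, and let $y\in Z_u^+$ satisfy $h_U(y,v)\ge\kappa/2$. Let $\cC$ be the cluster of $y$ in $\Lambda_v\setminus U$. Call $x\in\cC$ an \emph{exit} if its intrinsic distance from $y$ is at most $A/\eps$ and
\begin{equation}\label{eq:exit}
x+e_1\in Z_v^+,\qquad h_{U\cup\cC}(x+e_1,w)\ge\kappa .
\end{equation}
Then $\cC$ has at least $\alpha\eps^{-2}$ exits with probability at least $c\eps$.
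\end{lemma}

\begin{proof}
Let $M=\E|\cC\cap Z_v|$, so that $M\ge\kappa/(2\eps)$. For a constant $R$ to be chosen, put $H(x)=h_{U\cup\cC}(x+Re_1,w)$. By \eqref{eq:damage} and \eqref{eq:hzero},
\[
\E\sum_{x\in\cC\cap Z_v}H(x)\ge\kappa_0M-C_0(I_1+I_2).
\]
Here $I_1$ and $I_2$ are the expected sums of $\tau(x+Re_1,x')$ over $x\in\cC\cap Z_v$ and over $x'\in U\cap\Lambda_w$ and $x'\in\cC$, respectively.

Since $\bP(x\in\cC)\le C\ell^{2-d}$ on $Z_v$, we have $I_1\le C\ell^{2-d}|U\cap\Lambda_w|\chi\le C\delta/\eps$. The tree-graph bound gives
\[
I_2\le\sum_z\bP(z\in\cC)\sum_{x\in Z_v}\Theta(x-z),\qquad\Theta(r)=\tau_{p_c}(r)\,\tau_{p_c}^{*2}(r+Re_1),
\]
and $\sum_r\Theta(r)\le CR^{6-d}$. We split the sum over $z$ into three parts.
\begin{itemize}
\item The points $z\in Z_v$ contribute at most $CR^{6-d}M$.
\item The other points within distance $\sqrt\ell$ of $Z_v$ contribute at most $C\ell^{d-1/2}\ell^{2-d}=o(1/\eps)$.
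\item The remaining points contribute at most $\chi\sum_{|r|>\sqrt\ell}\Theta(r)=o(1/\eps)$.
\end{itemize}

Choose $R$ so that $C_0CR^{6-d}\le\kappa_0/4$. Then set $\kappa=(p_c/2)^R\kappa_0/4$, and then take $\delta$ small. For small $\eps$ we obtain $\E\sum_{x\in\cC\cap Z_v}H(x)\ge\kappa_0M/2$. Since $H\le C_0$, the expected number of $x\in\cC\cap Z_v$ with $H(x)\ge\kappa_0/4$ is at least $\kappa_0M/(4C_0)\ge c/\eps$.

Discard those $x$ for which the segment $x,x+e_1,\dots,x+Re_1$ meets $U$. Their expected number is at most $C\ell^{2-d}(R+1)|U\cap\Lambda_v|\le C$. For each remaining $x$, let $\tilde x$ be the last point of the segment in $\cC$. It is not the endpoint, because $H(x)>0$. The rest of the segment lies in $\Lambda_w\setminus(U\cup\cC)$. By the Harris inequality,
\[
h_{U\cup\cC}(\tilde x+e_1,w)\ge q^RH(x)\ge\kappa .
\]
The map $x\mapsto\tilde x$ is at most $R$-to-one. So the expected number of points of $\cC$ satisfying \eqref{eq:exit} is at least $c/\eps$.

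By BK, the expected sum of the intrinsic distances from $y$ to the points of $\cC$ is at most $\chi^2$. The expected number of points at intrinsic distance more than $A/\eps$ is thus at most $C/(A\eps)$. For large $A$, the number $\Xi$ of exits therefore has $\E\Xi\ge c_1/\eps$ for some $c_1>0$.

Finally, $\Xi\le|\cC|$. By \eqref{eq:vol}, $\E[\Xi;\Xi<\alpha\eps^{-2}]\le C\sqrt\alpha/\eps$, which is at most $c_1/(2\eps)$ for small $\alpha$. By Cauchy--Schwarz,
\[
\bP(\Xi\ge\alpha\eps^{-2})\ge\frac{(c_1/2\eps)^2}{\chi^3}\ge c\eps .\qedhere
\]
\end{proof}

\subsection{Chains of clusters}

Let $\xi$ be a second percolation configuration, independent of $\omega$. A \emph{bead} is a set of at least $\alpha\eps^{-2}$ vertices, any two of which are joined inside the set by an $\omega$-open path of length at most $2A/\eps$.

Fix $m$, and call $(0,0),(0,2),\dots,(0,2m)$ the \emph{starting sites}. A \emph{chain} is a sequence of beads $B_0,\dots,B_{m-1}$ with two properties. Consecutive beads are joined by a $\xi$-open edge, and $B_i\subseteq\Lambda_{v_i}$ for some path of arrows $v_0\to\dots\to v_{m-1}$ from a starting site. Let $\Gamma$ be the largest size of a family of chains all of whose beads are disjoint.

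\begin{proposition}\label{prop:chains}
There are constants $K,m_0,\eps_0,c>0$ such that, if $\eps\le\eps_0$, $m\ge m_0$ and $\xi$ has density at least $K\eps$, then $\E\Gamma\ge c\,m\,\eps^3\ell^d$.
\end{proposition}

\begin{proof}
By monotonicity, let $\xi$ have density exactly $K\eps$. Call two arrows \emph{near} if $\Lambda_v\cap\Lambda_{v'}\ne\emptyset$ for some endpoint $v$ of the first and some endpoint $v'$ of the second. Each arrow is near at most $Q=Q(d)$ arrows. We shall choose a small constant $\beta$, then $K$, then a large constant $V$, and finally $\eps_0$.

We explore $\omega$ while keeping a set $U$ of used vertices, which is initially empty. Every revealed edge of $\omega$ will have an endpoint in $U$. Given the past, the configuration off $U$ is therefore ordinary percolation.

Step 1: trials.\\
Let $s=\lfloor\alpha\eps^{-2}/2\rfloor$. A \emph{seed} for the arrow $u\to v$ is a set $Y\subseteq Z_u^+$ of $2s$ points, each satisfying $h_U(y,v)\ge\kappa$ at the time the seed is created. We split it into two halves, one for each arrow leaving $v$.

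To \emph{try} the arrow $v\to w$, go through the points $y$ of its half in order. Reveal $\xi$ on the edge $\{y-e_1,y\}$. If this edge is open and $y\notin U$, explore the cluster of $y$ in $\Lambda_v\setminus U$, adding its vertices to $U$ one at a time.

The trial \emph{succeeds} as soon as one of these clusters has at least $\alpha\eps^{-2}$ exits, in the sense of Lemma \ref{lem:one} with $U$ taken just before that cluster was explored. The intrinsic ball of radius $A/\eps$ about $y$ is then a bead. The points $x+e_1$, for $2s$ of the exits $x$, form a seed for $v\to w$. The trial \emph{fails} if the half is exhausted. It also fails, and stops at once, when it has added $\lfloor V\eps^{-2}\rfloor$ vertices to $U$.

Distinct beads are disjoint and each bead gives one seed. So no variable of $\xi$ is examined twice.

For a starting site $v$, we need a seed for the arrow from $u=v-(1,1)$. If $U$ is sparse, then
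\[
\sum_{y\in Z_u}\sum_{x\in U\cap\Lambda_v}\tau(y,x)\le\delta\ell^{d-2}\chi\le C\delta\ell^d .
\]
Decrease $\delta$ if necessary. By \eqref{eq:damage} and \eqref{eq:hzero}, half of the points of $Z_u$ then have $h_U(y,v)\ge\kappa$. We take $2s$ of them as a seed. For such seeds we use independent coins of bias $K\eps$ in place of $\xi$.

Step 2: rounds.\\
A \emph{round} consists of depth-first searches from the starting sites, taken from bottom to top. Each search begins by creating a seed as above. At the current site it tries the downward arrow first and then the upward one, skipping any arrow whose head has already been visited in this round. After a success it moves to the head. When both arrows are used up, the site \emph{dies} and the search returns to the previous site. A search ends when it reaches level $m$, which produces a chain, or when its starting site dies.

In a round each arrow is tried at most once, so each $\Lambda_v$ gains at most $QV\eps^{-2}$ used vertices. We perform
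\[
\lfloor\delta\ell^{d-2}\eps^2/(QV)\rfloor\asymp\eps^3\ell^d
\]
rounds, without resetting $U$. Then $U$ stays sparse throughout. It remains to show that each round produces at least $cm$ chains in expectation.

Step 3: most trials succeed.\\
Consider a trial of $v\to w$ with seed $Y$, and let $U'$ be the set it adds to $U$. Call it \emph{harmless} if
\[
\sum_{y'\in Y'}\sum_{x\in U'}\tau(y',x)\le\eps^{-20/11}
\]
for every seed $Y'$ created earlier in this round for an arrow near $v\to w$. This includes $Y$ itself. Given the past, the left side has mean at most
\[
K\eps\sum_{y'\in Y'}\sum_{y\in Y}\tau^{*2}(y-y')\le CK\eps\,|Y'|\,|Y|^{4/d}\le CK\eps^{-19/11},
\]
where we used $d\ge11$. So the trial is harmless except with probability $CQK\eps^{1/11}$.

The clusters it starts to explore have expected total size at most $sK\eps\chi$. Hence it reaches the volume limit with probability at most $CK/V$.

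Call a point $y$ of its half \emph{live} if $h_U(y,v)\ge\kappa/2$ when its turn comes. By Lemma \ref{lem:one}, each live point ends the trial with conditional probability at least $cK\eps^2$. The probability of passing $s/2$ live points without ending is thus at most $e^{-cK}$.

Call the trial \emph{sound} if none of these three exceptional events occurs. Given $\beta$, we choose $K$, $V$ and $\eps_0$ so that every trial is sound with conditional probability at least $1-\beta$, given the past.

Suppose that our trial is sound, as are all earlier trials of the round on arrows near it. Every trial that has added vertices to $\Lambda_v$ since the creation of $Y$ is among these, and its arrow is also near the arrow of $Y$. By \eqref{eq:damage}, the total decrease of $h_U(y,v)$ over $y\in Y$ is at most $C_0Q\eps^{-20/11}\le\kappa s/4$. So at most $s/2$ points of $Y$ fall below $\kappa/2$. The half cannot be exhausted without passing $s/2$ live points, and hence the trial succeeds.

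Step 4: counting chains in one round.\\
By Step 3, we can couple the round with i.i.d.\ Bernoulli$(1-\beta)$ marks on the arrows so that the trial of a marked arrow is always sound. Call a site \emph{safe} if all arrows near its two outgoing arrows are marked. An arrow leaving a safe site succeeds whenever it is tried.

The safe sites form a process with fixed range of dependence. By \cite{LSS}, for small $\beta$ they dominate independent site percolation with density as close to $1$ as we wish. At a fixed density close to $1$, the probability that no oriented path joins a starting site to level $m$ is at most $Ce^{-cm}$ \cite[Section 10]{Du}. Increase the density slightly, and apply the sprinkling inequality \cite[Theorem 2.45]{Gr} and Menger's theorem. It follows that, for $m\ge m_0$, with probability at least $1/2$ there are $r\ge cm$ disjoint paths of safe sites from starting sites to level $m$. Call them $\gamma_1,\dots,\gamma_r$, from bottom to top.

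We show by induction on $i\le r$ that the round produces an $i$th chain, and that until then it visits no site above $\gamma_i$. After the $(i-1)$st chain, no site of $\gamma_i$ has been visited. Before the next chain is produced, no site of $\gamma_i$ can die. Indeed, consider the first one to do so. Its successor on $\gamma_i$ must have been visited, since the arrow to it succeeds if tried. That successor would have died earlier.

By planarity, there are only two ways to get above $\gamma_i$. One is to start above it, which happens only after the first site of $\gamma_i$ dies. The other is to step up from a site at which $\gamma_i$ steps down, which happens only after the successor of that site on $\gamma_i$ dies. Both are impossible. Since the first site of $\gamma_i$ does not die, an $i$th chain is produced. This completes the induction.
\end{proof}

\subsection{Details of the proof}

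\begin{proposition}\label{prop:eig}
There are $\eps_0,c_0>0$ such that the following hold for $\eps\le\eps_0$ and $0<|k|\le c_0\sqrt\eps$.\\
(i). If $p\ge p_c-\eps/2$, then $\lambda(k)\ge c\min\{\mu/\log(1/\eps),\ \eps^3|k|^2,\ \mu|k|^2/\eps\}$.\\
(ii). If $p\ge p_c+K\eps$, then $\lambda(k)\ge c\min\{\mu/\log(1/\eps),\ \eps^3|k|^2\}$.
\end{proposition}

\begin{proof}
By symmetry, assume that $|k_1|=|k|$. Let $F=e^{ik\cdot x}f(\theta_x\eta)$ be a minimizer for $\lambda(k)$. If $\cI(f)\ge\|f\|_2^2/2$, then $\lambda(k)\ge\mu/2$ and we are done. Otherwise we can normalize so that $\E f=1$ and $\|f\|_2^2\le2$. Write $\cW=\cW(F)$ and $\cI=\cI(F)$.

Let $m=\lfloor1/(10|k|\ell)\rfloor$, which exceeds any given constant if $c_0$ is small. All chains lie in a rectangular region $\mathcal R$ with sides at most $20m\ell$ and volume at most $Cm^2\ell^d$. Since $n\ge2\pi/|k|$, we may regard $\mathcal R$ as part of $\T$.

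Step 1: colors.\\
In case (i), take $\omega'\ge\omega$ of density $p-\eps/2$ in the monotone coupling. Let $J=\lceil4K\rceil$, and let $\xi^1,\dots,\xi^J$ be independent of each other and of $(\omega,\omega')$. Choose their density so that each $\eta^j=\omega'\vee\xi^j$ has law $\pi_p$. This density is at least $\eps/2$, so $\xi=\bigvee_j\xi^j$ has density at least $K\eps$.

In case (ii), let $J=1$ and $\eta^1=\omega\vee\xi^1$, with $\xi=\xi^1$ chosen so that $\eta^1$ has law $\pi_p$. Again $\xi$ has density at least $K\eps$.

Let $F^j=F(\cdot,\eta^j)$. For $j\ne1$, the correlation of $\eta^1(e)$ and $\eta^j(e)$ is at least $1-C\eps$. Hence
\begin{equation}\label{eq:color}
\E|F^j(x)-F^1(x)|^2\le C\eps\,\cI .
\end{equation}

Step 2: variation along the chains.\\
Take a family of $\Gamma$ disjoint chains. For a bead $B$, let $\bar F^j(B)$ be the average of $F^j$ over $B$. Let $B,B'$ be consecutive beads, joined by an edge of $\xi^j$. Any two points of $B\cup B'$ are joined inside this set by an $\eta^j$-open path of length at most $C/\eps$. By Cauchy--Schwarz,
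\[
|\bar F^j(B)-\bar F^j(B')|^2\le\frac C\eps\sum_{\{x,y\}\subseteq B\cup B'}\eta^j(xy)\,|F^j(x)-F^j(y)|^2 .
\]
Since beads have at least $\alpha\eps^{-2}$ points, we also have
\[
|\bar F^j(B)-\bar F^1(B)|^2\le C\eps^2\sum_{x\in B}|F^j(x)-F^1(x)|^2 .
\]
Let $S$ be the sum of $|\bar F^1(B)-\bar F^1(B')|^2$ over all pairs of consecutive beads in the family. The beads are disjoint, so these two bounds and \eqref{eq:color} give
\begin{equation}\label{eq:S}
\E S\le Cm^2\ell^d\big(\eps^{-1}\cW+\eps^3\cI\,\one\{J>1\}\big).
\end{equation}

Step 3: the ends of the chains.\\
Let $S'$ be the sum, over the first and last beads of all chains in the family, of the average of $|f(\theta_x\eta^1)-1|$ over the bead. These beads are disjoint and lie in a deterministic set of volume at most $Cm\ell^d$.

For a point $x$ of a bead, the event $A_x$ occurs that its $\omega$-cluster within the box $x+[-2N\ell,2N\ell]^d$ has at least $\alpha\eps^{-2}$ points. Let $g$ be the conditional expectation of $|f(\eta^1)-1|$ given the restriction of $\omega$ to $[-2N\ell,2N\ell]^d$. We may view $g$ as a function on $\Z^d$, and $\|g\|_*^2\le2\cI$. Proposition \ref{prop:cap}(ii) gives
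\begin{equation}\label{eq:Sp}
\E S'\le C\eps^2\,m\ell^d\,\E[g;A_0]\le Cm\ell^d\eps^3\sqrt{\cI\log(1/\eps)} .
\end{equation}

Step 4: conclusion.\\
For any chain, $|k\cdot(z_{v_{m-1}}-z_{v_0})|$ lies between $4(m-1)\ell|k|$ and $12m\ell|k|$, and hence in $[1/3,6/5]$. On $\Lambda_v$ we have $|k\cdot(x-z_v)|\le dN\ell|k|\le1/100$, if $c_0$ is small. So the averages of $e^{ik\cdot x}$ over the first and last beads differ by at least $1/4$. Summing over chains and using Cauchy--Schwarz,
\[
\Gamma/4\le S'+\sqrt{m\Gamma S}\le S'+\Gamma/8+2mS .
\]
Take expectations and apply Proposition \ref{prop:chains}, \eqref{eq:S} and \eqref{eq:Sp}. Since $m^2\asymp\eps/|k|^2$, we find that
\[
c\le\sqrt{\cI\log(1/\eps)}+\frac{\cW}{\eps^3|k|^2}+\frac{\eps\,\cI}{|k|^2}\,\one\{J>1\}.
\]
One of the three terms is at least $c/3$. As $\lambda(k)\ge\frac12(\cW/(2d)+\mu\cI)$, both claims follow.
\end{proof}

\begin{proof}[{\bf Proof of the upper bounds in Theorem \ref{thm:high}}]
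Let $b=\mu/\log(2+n\wedge L)$. By \eqref{eq:gap} and Lemma \ref{lem:mix}, it suffices to show that
\begin{equation}\label{eq:goal}
\lambda(k)\ge c\min\{D|k|^2,\ b\}\qquad\text{for all }k\ne0 .
\end{equation}

First let $\eps=\max\{2\eps_*,|k|^2/c_0^2\}$. Then $\mu\le\eps^4$ and $p\ge p_c-\eps/2$. If $\eps\le\eps_0$, then $\log(1/\eps)\le C\log(2+n\wedge L)$, and Proposition \ref{prop:eig}(i) gives
\begin{equation}\label{eq:first}
\lambda(k)\ge c\min\{\mu|k|^2/\eps_*,\ b\}.
\end{equation}
If $\eps>\eps_0$, then \eqref{eq:first} follows from \eqref{eq:crude}. This proves \eqref{eq:goal} when $p\le p_c+\mu^{1/4}$, since then $D\asymp\mu/\eps_*$.

Now let $p>p_c+\mu^{1/4}$, so that $D\asymp\eps_*^3$. Put $\eps=\min\{(p-p_c)/K,\eps_0\}\asymp\eps_*$. If $|k|\le c_0\sqrt\eps$, then $n\ge cL$, and Proposition \ref{prop:eig}(ii) gives \eqref{eq:goal}. Otherwise $|k|^2\ge c\eps_*$, and \eqref{eq:first} gives $\lambda(k)\ge cb$.
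\end{proof}

\section{Open questions}\label{sec:open}

1. For $d\ge11$, is the lower bound in Theorem \ref{thm:high}(iii) the order of $\tmix$ for all values of the parameters? We expect that it is.

2. Does Proposition \ref{prop:cap}(i) hold in every dimension with $\mg^{3/4}$ replaced by $\mg\sqrt{\log(2/\mg)}$? Part (ii) gives a bound of this form in high dimensions.

3. For $3\le d\le10$, does $\log\sigma^2(p_c,\mu)/\log\mu$ converge as $\mu\to0$?

\begin{thebibliography}{99}
\small
\bibitem{AB} M. Aizenman and D. J. Barsky. Sharpness of the phase transition in percolation models. \emph{Comm. Math. Phys.} 108, 1987.
\bibitem{AN} M. Aizenman and C. M. Newman. Tree graph inequalities and critical behavior in percolation models. \emph{J. Stat. Phys.} 36, 1984.
\bibitem{BA} D. J. Barsky and M. Aizenman. Percolation critical exponents under the triangle condition. \emph{Ann. Probab.} 19, 1991.
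\bibitem{BGN} D. J. Barsky, G. R. Grimmett and C. M. Newman. Percolation in half-spaces: equality of critical densities and continuity of the percolation probability. \emph{Probab. Theory Related Fields} 90, 1991.
\bibitem{BS} I. Benjamini and O. Schramm. Percolation beyond $\Z^d$, many questions and a few answers. \emph{Electron. Commun. Probab.} 1, 1996.
\bibitem{CHS} S. Chatterjee, J. Hanson and P. Sosoe. Subcritical connectivity and some exact tail exponents in high dimensional percolation. \emph{Comm. Math. Phys.} 403, 2023.
\bibitem{DFGW} A. De Masi, P. A. Ferrari, S. Goldstein and W. D. Wick. An invariance principle for reversible Markov processes. Applications to random motions in random environments. \emph{J. Stat. Phys.} 55, 1989.
\bibitem{Du} R. Durrett. Oriented percolation in two dimensions. \emph{Ann. Probab.} 12, 1984.
\bibitem{FH} R. Fitzner and R. van der Hofstad. Mean-field behavior for nearest-neighbor percolation in $d>10$. \emph{Electron. J. Probab.} 22, 2017.
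\bibitem{Gr} G. Grimmett. \emph{Percolation}. Second edition, Springer, 1999.
\bibitem{GM} G. R. Grimmett and J. M. Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430, 1990.
\bibitem{GHL} C. Gu, T. Hutchcroft and X. Li. Diffusivity and metric exponents for slightly supercritical percolation in high dimensions. arXiv:2611.30115.
\bibitem{GJ} C. Gu, J. Jiang, Y. Peres, Z. Shi, H. Wu and F. Yang. Random walk on dynamical percolation in Euclidean lattices: separating critical and supercritical regimes. arXiv:2407.15162.
\bibitem{HPS} O. H\"aggstr\"om, Y. Peres and J. E. Steif. Dynamical percolation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33, 1997.
\bibitem{Hara} T. Hara. Decay of correlations in nearest-neighbor self-avoiding walk, percolation, lattice trees and animals. \emph{Ann. Probab.} 36, 2008.
\bibitem{HS} J. Hermon and P. Sousi. A comparison principle for random walk on dynamical percolation. \emph{Ann. Probab.} 48, 2020.
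\bibitem{HN} R. van der Hofstad and A. Nachmias. Hypercube percolation. \emph{J. Eur. Math. Soc.} 19, 2017.
\bibitem{Hut20} T. Hutchcroft. New critical exponent inequalities for percolation and the random cluster model. \emph{Probab. Math. Phys.} 1, 2020.
\bibitem{Hut21} T. Hutchcroft. Power-law bounds for critical long-range percolation below the upper-critical dimension. \emph{Probab. Theory Related Fields} 181, 2021.
\bibitem{HMS} T. Hutchcroft, E. Michta and G. Slade. High-dimensional near-critical percolation and the torus plateau. \emph{Ann. Probab.} 51, 2023.
\bibitem{KN09} G. Kozma and A. Nachmias. The Alexander--Orbach conjecture holds in high dimensions. \emph{Invent. Math.} 178, 2009.
\bibitem{KN11} G. Kozma and A. Nachmias. Arm exponents in high dimensional percolation. \emph{J. Amer. Math. Soc.} 24, 2011.
\bibitem{LPW} D. A. Levin and Y. Peres. \emph{Markov Chains and Mixing Times}. Second edition, Amer. Math. Soc., 2017.
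\bibitem{LSS} T. M. Liggett, R. H. Schonmann and A. M. Stacey. Domination by product measures. \emph{Ann. Probab.} 25, 1997.
\bibitem{PSoS} Y. Peres, P. Sousi and J. E. Steif. Mixing time for random walk on supercritical dynamical percolation. \emph{Probab. Theory Related Fields} 176, 2020.
\bibitem{PSS} Y. Peres, A. Stauffer and J. E. Steif. Random walks on dynamical percolation: mixing times, mean squared displacement and hitting times. \emph{Probab. Theory Related Fields} 162, 2015.
\bibitem{SS} O. Schramm and J. E. Steif. Quantitative noise sensitivity and exceptional times for percolation. \emph{Ann. of Math.} 171, 2010.
\bibitem{Zh} Y. Zhang. Critical behavior for maximal flows on the cubic lattice. \emph{J. Stat. Phys.} 98, 2000.
\end{thebibliography}

\end{document}
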